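\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbT}{\mathbb T}

\title{Degree bounds for polynomials with small integer values at equispaced nodes via local degree reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study polynomials that map $\{0,\ldots,n\}$ into $\{0,\ldots,m\}$. For $m=1$, von zur Gathen \& Roche conjectured that a nonconstant polynomial of this kind has degree $n-O(1)$. The previous bound, $n-O(n^{0.525})$, rests on gaps between primes, and the Riemann hypothesis would only improve it to $n-O(\sqrt n\log n)$. We prove the bound $n-O(n^{1/3}\log^{2/3}n)$ without using primes. More generally, for every $m$ the degree is either at most $\log m$ or at least $n-O(n^{1/3}\log^{2/3}(mn))$. This settles the problem of intermediate degrees left open by Cohen, Shpilka \& Tal: all degrees are $o(n)$ or $n-o(n)$ if and only if $\log m=o(n)$. It also lowers the exponent for the minimal Fourier degree of symmetric Boolean functions from $0.525$ to $1/3$. The proof applies a local degree reduction, resembling that of Adcock \& Shadrin, to linear recurrences satisfied by the values. By a separate argument, we find the exact order of the largest possible drop in degree when $n^{0.525}\le\log m\le n/2$.
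\end{abstract}

\section{Introduction}

This paper concerns the degree of a polynomial whose values at the nodes $0,1,\ldots,n$ are integers between $0$ and $m$. Any such values are interpolated by a polynomial of degree at most $n$. In 1997, von zur Gathen \& Roche \cite{GR} asked how far below $n$ the degree can drop. For $m=1$ this is the question of the least degree of a nonconstant symmetric Boolean function of $n$ variables. They conjectured that the drop is bounded by a constant, and they bounded it by the gaps between consecutive primes. By the theorem of Baker, Harman \& Pintz \cite{BHP}, it is therefore $O(n^{0.525})$. To our knowledge, all improvements to date have come from better estimates for prime gaps.

Less is known for larger ranges. Cohen, Shpilka \& Tal \cite{CST} proved that the drop is $O(n/\log\log n)$ when $m<n$. They also proved that every nonlinear polynomial has degree $n-o(n)$ when $m\le n^{1.475-\delta}$. For general polynomial ranges, they showed that the degree is either small or at least $n/3-o(n)$. Whether degrees between $n/3$ and $n-o(n)$ can occur was left open.

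Our main contribution is the bound $O(n^{1/3}\log^{2/3}(mn))$ for the drop, valid for every polynomial of degree greater than $\log m$. It excludes intermediate degrees for all subexponential ranges, which is best possible. For $m=1$ it does not prove the conjecture of \cite{GR}, but it is stronger than what the prime gap bound gives under the Riemann hypothesis. We complement it with upper and lower bounds of matching order for large $m$.

The proof shares its local viewpoint with an idea from numerical analysis. Adcock \& Shadrin \cite{AS} studied polynomials that are bounded at equispaced nodes and are at most $1/\epsilon$ on a larger domain. They showed that the second bound allows one to replace the polynomial locally by one of much lower degree, governed by $\log(1/\epsilon)$. We make a similar replacement, by factorization, in the characteristic polynomial of a recurrence satisfied by the values. Since the values are integers, sufficiently accurate local estimates become exact identities.

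The paper is organized as follows. Section \ref{s:overview} recalls the prime gap bound, describes the method and states the results. In \S\ref{s:rec} we show that the values near the central node satisfy a recurrence, and in \S\ref{s:ext} that this recurrence extends outwards. The upper bounds are proved in \S\ref{s:proofs}. Section \ref{s:ex} contains the examples that give the lower bounds, and \S\ref{s:concl} lists some open problems.

\section{Overview of the paper}\label{s:overview}

\subsection{Notation}

Throughout, $n\ge2$ and $m\ge1$ are integers with $\log m<n$, logarithms are natural, and
\[
L=\log(mn).
\]
Let $\cF(n,m)$ be the set of polynomials of degree at most $n$ that map $\{0,\ldots,n\}$ into $\{0,\ldots,m\}$. For large $m$ it contains polynomials of low degree, such as $x^d$ with $n^d\le m$. We set these aside and define
\[
\Gamma(n,m)=\max\{n-\deg f: f\in\cF(n,m),\ \deg f>\log m\}.
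\]
For $m\le2$, the condition $\deg f>\log m$ just says that $f$ is nonconstant.

We write $(Ef)(x)=f(x+1)$ and $\Delta=E-1$. For a Laurent polynomial $F$, we denote by $\langle F\rangle$ its constant term, by $\|F\|_1$ the sum of the moduli of its coefficients, and by $\|F\|_{\bbT}$ its maximum modulus on the unit circle. The letter $C$ denotes an absolute constant whose value may change.

We use Siegel's lemma in the following form \cite[Lem.\ 2.9.1]{BG}. An integer matrix with $N$ columns, rank at most $r<N$ and entries of modulus at most $m$ has a nonzero integer null vector with entries of modulus at most $(Nm)^{r/(N-r)}$.

\subsection{The prime gap bound}

\begin{theorem}[von zur Gathen \& Roche \cite{GR}]
If $p\le n+1$ is prime, then $\Gamma(n,1)\le n+1-p$.
\end{theorem}

This gives $\Gamma(n,1)=O(n^{0.525})$ unconditionally, and $O(\sqrt n\log n)$ under the Riemann hypothesis. Cram\'er's conjecture would give $O(\log^2n)$. The arguments of \cite{CST,KLMMV,ST} also rest on congruences modulo large primes.

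\subsection{The role of local degree reduction}

We first describe the method informally, ignoring constants. Suppose that $\deg f=n-k$. Then the sequence $(-1)^jf(j)$ has $k$ vanishing moments with respect to the binomial weight. Put $s=\sqrt{k/n}$. On the $sn$ central nodes, the frequencies below $s$ are then absent from this sequence, up to an error $e^{-k}$.

An integer sequence with such a spectral gap has vanishing Hankel determinants. This is the mechanism behind the P\'olya--Carlson theorem \cite{Polya}. Here it produces a recurrence of order $L/s^2$ whose characteristic polynomial $Q$ has size $e^{O(L)}$. To extend the recurrence outwards, one would like to use multiples of $Q$ as test functions in the moment conditions. This requires $L/s^2\ll k$, that is, $k\gg\sqrt{nL}$.

We avoid this cost by a local factorization, which resembles the idea of \cite{AS}. Only frequencies of order $s$ matter. On that scale, the global bound on $Q$ makes it a polynomial of degree $O(L/s)$ times a controlled factor without zeros. So we need only $L/s\ll k$, that is, $k\gg n^{1/3}L^{2/3}$. Once the recurrence holds on a longer window, the spectral gap widens, which yields a shorter recurrence. We repeat this until the order is $O(L)$.

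The theorem of \cite{AS} itself requires many more nodes than the degree, whereas here their ratio tends to one. We therefore prove the local estimates directly.

\subsection{Main result}

\begin{theorem}[Degree bound]\label{t:main}
There is an absolute constant $C$ such that
\[
\Gamma(n,m)\le Cn^{1/3}\log^{2/3}(mn).
\]
In particular, every nonconstant symmetric Boolean function of $n$ variables has degree at least $n-Cn^{1/3}\log^{2/3}n$.
\end{theorem}

\begin{corollary}[Intermediate degrees]\label{c:inter}
Let $m=m(n)$.
\begin{itemize}
\item[(a)] We have $\log m=o(n)$ if and only if, for every $\delta\in(0,1/2)$ and all large $n$, no $f\in\cF(n,m)$ has degree in $[\delta n,(1-\delta)n]$.
\item[(b)] If $m\le n^c$ for a fixed $c$ and $n$ is large, then every $f\in\cF(n,m)$ has degree at most $c$ or at least $n-O_c(n^{1/3}\log^{2/3}n)$. If $m<n$, the second alternative holds for every nonconstant $f$.
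\end{itemize}
\end{corollary}

For $F:\{0,1\}^n\to\mathbb R$ and $S\subseteq\{1,\ldots,n\}$, let $\widehat F(S)=2^{-n}\sum_xF(x)(-1)^{\sum_{i\in S}x_i}$.

\begin{corollary}[Minimal Fourier degree]\label{c:fourier}
Let $F:\{0,1\}^n\to\{0,1\}$ be symmetric, and not a constant, the parity function or its complement. Then $\widehat F(S)\ne0$ for some $S$ with $1\le|S|\le Cn^{1/3}\log^{2/3}n$.
\end{corollary}

\begin{remark}[Learning symmetric juntas]
The earlier bounds for $|S|$ were $O(n/\log n)$, due to Kolountzakis et al.\ \cite{KLMMV}, and $O(n^{0.525})$, due to Shpilka \& Tal \cite{ST}. As explained in those papers, this quantity is the exponent in the running time of the algorithm of Mossel, O'Donnell \& Servedio \cite{MOS}. Thus a symmetric function of $n$ unknown variables out of $N$ can be learned from uniform examples in time $N^{O(n^{1/3}\log^{2/3}n)}\,\mathrm{poly}(2^n,N)$.
\end{remark}

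\subsection{A sharp bound for large ranges}

Theorem \ref{t:main} has the right order when $\log m$ is proportional to $n$. For large ranges we can also find a recurrence by arithmetic means, starting from the ends of the interval. This gives the right order for a much wider set of $m$.

\begin{theorem}[Large ranges]\label{t:large}
If $\log m\le n/2$, then
\[
\left\lfloor\tfrac14\log(m/2)\right\rfloor\le\Gamma(n,m)\le C(\log m+n^{0.525}).
\]
Hence $\Gamma(n,m)$ has the exact order $\log m$ whenever $n^{0.525}\le\log m\le n/2$ and $n$ is large.
\end{theorem}

The lower bound is a pigeonhole version of a lattice construction in \cite{CST}. The new part is the upper bound.

\section{Spectral gaps and recurrences}\label{s:rec}

In this section and the next, $n\ge3$, so that $L\ge1$. We fix a nonzero $f\in\cF(n,m)$ and put
\[
T=\lfloor n/2\rfloor,\qquad k=2T-\deg f.
\]
To an integer $1\le W\le T$ we always attach the quantities
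\[
s=W/T,\qquad \omega=Ts^2=sW.
\]
We call $W$ \emph{admissible} if
\begin{equation}\label{adm}
s\le1/100,\qquad \min\{\omega,k\}\ge AL/s.
\end{equation}
Here $A$ is an absolute constant, taken large enough for the finitely many estimates below. The constants $C$ in \S\ref{s:rec}--\ref{s:ext} do not depend on $A$.

\subsection{Reformulation in terms of moments}

Let $g_j=(-1)^jf(T+j)$ for $|j|\le T$, and $g_j=0$ otherwise. Put $G(z)=\sum_jg_jz^{-j}$. Then $\langle Gz^j\rangle=g_j$ and $\|G\|_1\le(n+1)m\le e^{2L}$.

We regard Laurent polynomials in $z$ also as functions of
\[
w=\frac{z-1}{z+1}.
\]
They are analytic for $|w|<1$, and $\big|\log|z|\big|\le3|w|$ for $|w|\le1/2$. The unit circle corresponds to the line $w=iy$, and normalized arc length to $d\mu=dy/(\pi(1+y^2))$. For $u$ analytic on the closed disc $|w|\le\rho$, we write $|u|_\rho$ for its maximum modulus there. Define
\[
K=\Big(\frac{(1+z)^2}{4z}\Big)^T=(1-w^2)^{-T}=\sum_jb_jz^j,\qquad b_j=4^{-T}\binom{2T}{T+j}.
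\]

For $0\le a<k$, the Laurent polynomial $Kw^a=(4z)^{-T}(1+z)^{2T-a}(z-1)^a$ has exponents in $[-T,T]$. It vanishes at $z=-1$ to order greater than $\deg f$. Therefore
\begin{equation}\label{mom}
\langle GKu\rangle=0\quad\text{for every polynomial $u(w)$ of degree less than $k$.}
\end{equation}

For admissible $W$, we localize this identity by means of
\[
J_W(F)=\int_{-2s}^{2s}(FK)\big|_{w=iy}\,d\mu(y)=\frac1{\pi i}\int_{-2is}^{2is}\frac{FK}{1-w^2}\,dw.
\]
Let $u(w)$ be a polynomial of degree $a\le\omega$. For $|y|\ge2s$ we have $|u(iy)|\le(|y|/2s)^a|u|_{2s}$. The function $y^a(1+y^2)^{-T}$ decreases for $y\ge2s$, and $(1+4s^2)^{-T}\le e^{-3\omega}$. Hence, for every Laurent polynomial $F$,
\begin{equation}\label{tail}
|\langle FKu\rangle-J_W(Fu)|\le\|F\|_1e^{-3\omega}|u|_{2s}.
\end{equation}
Together with \eqref{mom}, this gives
\begin{equation}\label{locmom}
|J_W(Gu)|\le e^{2L-3\omega}|u|_{2s},\qquad \deg u<\min\{\omega,k\}.
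\end{equation}

\subsection{A spectral gap at small scales}

We say that $g$ has a \emph{spectral gap at scale $W$} if
\begin{equation}\label{gap}
|J_W(Gu)|\le e^{-\omega/2}|u|_{12s}\quad\text{for every $u$ analytic on $|w|\le12s$.}
\end{equation}

\begin{lemma}\label{l:base}
If $W$ is admissible and $\omega\le k$, then $g$ has a spectral gap at scale $W$.
\end{lemma}

\begin{proof}
Let $|u|_{12s}=1$, and let $u_1$ consist of the Taylor terms of $u$ of degree less than $\omega$. Cauchy's estimates give $|u_1|_{2s}\le2$ and $|u-u_1|_{2s}\le2e^{-\omega}$. Since $0<K\le1$ on the line $w=iy$, the bound \eqref{locmom} yields $|J_W(Gu)|\le4e^{2L-\omega}\le e^{-\omega/2}$.
\end{proof}

\subsection{From a spectral gap to a recurrence}

Put $C_0=3\cdot10^6$.

\begin{theorem}[Existence of a recurrence]\label{t:rec}
Let $W$ be admissible, and let $g$ have a spectral gap at scale $W$. Then there is a nonzero $Q\in\bbZ[z]$ with
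\[
\deg Q\le C_0L/s^2,\qquad \|Q\|_1\le e^{2L},\qquad \langle GQz^j\rangle=0\quad(|j|\le W/1200).
\]
\end{theorem}

\begin{proof}
We first show that every Laurent polynomial $\phi$ with exponents in $[-W/300,W/300]$ satisfies
\begin{equation}\label{bern}
|\langle G\phi\rangle|\le2e^{2L}\Big(\sup_{w=iy,\ |y|\ge s/30}|\phi|+e^{-\omega/100}\|\phi\|_{\bbT}\Big).
\end{equation}
Let $M=\lceil\omega/100\rceil$ and $u_0=\sum_{a<M}\binom Ta(-w^2)^a$. The product $Ku_0$ is the classical maximally flat filter. At $w=iy$ it equals the probability of fewer than $M$ successes in $T$ trials with success probability $y^2/(1+y^2)$. Thus $0\le Ku_0\le1$, and
\[
1-Ku_0\le\binom TMy^{2M}\le(eTy^2/M)^M\le e^{-M},\qquad |y|\le s/30.
\]
Moreover,
\[
|u_0|_{12s}\le\sum_{a\le\omega/100}\frac{(144\omega)^a}{a!}\le(14400e)^{\omega/100}\le e^{\omega/8}.
\]
By the maximum principle, $|\phi|_{12s}\le e^{36sW/300}\|\phi\|_{\bbT}\le e^{\omega/8}\|\phi\|_{\bbT}$. So \eqref{gap} gives $|J_W(Gu_0\phi)|\le e^{-\omega/4}\|\phi\|_{\bbT}$. Now \eqref{bern} follows from
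\[
\langle G\phi\rangle=J_W(Gu_0\phi)+\int_{|y|\le2s}G\phi\,(1-Ku_0)\,d\mu+\int_{|y|>2s}G\phi\,d\mu.
\]

Next we find many polynomials for which the right side of \eqref{bern} is small. Set
\[
q=\lceil300/s\rceil,\qquad D=\lceil5qL\rceil,\qquad N=2qD.
\]
Then $2N\le C_0L/s^2$, and \eqref{adm} gives $D\le\omega/100$ and $N\le W/1200$. Let $S(z)=(1+z+\cdots+z^{q-1})/q$. The space
\[
\mathcal V=\{S(z)^D\psi(z^q):\deg\psi<D\}
\]
has dimension $D$ and consists of polynomials of degree less than $N$.

Write $z=e^{it}$, so that $y=\tan(t/2)$. If $|y|\ge s/30$, then $|S|\le1/(q|\sin(t/2)|)\le1/9$. If $|t|\le\pi/q$, then $|S|\ge2/\pi$, and $z^q$ covers the unit circle as $t$ runs through this range. So for $\phi\in\mathcal V$, the supremum in \eqref{bern} is at most $(\pi/18)^D\|\phi\|_{\bbT}\le e^{-D}\|\phi\|_{\bbT}$. Consequently
\[
|\langle Gz^j\phi\rangle|\le4e^{2L-D}\|\phi\|_{\bbT},\qquad \phi\in\mathcal V,\ |j|\le W/600.
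\]

Consider the integer matrix $\cA=(g_{j+l})$, with rows $|j|\le W/600$ and columns $0\le l<N$. Its Euclidean operator norm is at most $\|G\|_1\le e^{2L}$. It has at most $n$ rows and $n$ columns, so its norm on the coefficient vectors of $\mathcal V$ is at most $4ne^{2L-D}\le e^{5L-D}$. By the min--max principle,
\[
\det(\cA^{\top}\cA)^{1/2}\le e^{2LN+D(5L-D)}=e^{D(4qL+5L-D)}<1.
\]
The determinant is an integer, so it vanishes. Hence there is a nonzero polynomial $Q_*$ of degree less than $N$ with $\langle GQ_*z^j\rangle=0$ for $|j|\le W/600$.

Finally, consider the matrix $(g_{j+l})$ with rows $|j|\le W/1200$ and columns $0\le l<2N$. Its kernel contains $z^aQ_*$ for $0\le a\le N$, so its rank is less than $N$. Siegel's lemma gives a nonzero integer null vector $Q$ with $\|Q\|_1\le(2N)^2m\le e^{2L}$.
\end{proof}

\section{Extending a recurrence}\label{s:ext}

For $Q\in\bbZ[z]$, we write $H=GQ=\sum_jh_jz^{-j}$, so that $h_j=\langle GQz^j\rangle$ is an integer. We call a nonzero $Q$ a \emph{$W$-recurrence} if
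\[
\deg Q\le4C_0L/s^2,\qquad \|Q\|_1\le e^{2L},\qquad h_j=0\quad(|j|<W).
\]
In this case $\|H\|_1\le e^{4L}$.

\subsection{Local degree reduction}

The following lemma replaces the degree $L/s^2$ by $L/s$. Its lower bound on an arc uses Jensen's formula in the manner of Borwein, Erd\'elyi \& K\'os \cite{BEK}.

\begin{lemma}\label{l:local}
Let $W$ be admissible and let $Q$ be a $W$-recurrence. Then $Q=\Pi V$, where $\Pi$ is a polynomial in $w$ and $V$ is analytic on $|w|\le12s$, with the following properties. The zeros of $\Pi$ lie in $|w|\le6s$, we have $|\Pi|\ge1$ on $|w|=12s$, and
\[
\deg\Pi\le CL/s,\qquad |\Pi|_{3s},\ |V|_{12s},\ |1/V|_{3s}\le e^{CL/s}.
\]
\end{lemma}

\begin{proof}
We have $|Q|_{24s}\le e^{2L+72s\deg Q}$. Since $Q$ is a nonzero integer polynomial, Jensen's formula gives $\int\log|Q|\,d\mu\ge0$. Also $\log|Q|\le2L$ on the unit circle, and $\mu([-s,s])\ge s/2$. Hence $|Q|\ge e^{-4L/s}$ at some point $w_0$ with $|w_0|\le s$. So for some $\nu\le CL/s$,
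\[
|Q|_{24s}\le e^\nu,\qquad |Q|\ge e^{-\nu}\ \text{ at }w_0.
\]

Let $a_1,\ldots,a_d$ be the zeros of $Q$ in $|w|\le6s$, counted with multiplicity. Put $\Pi=\prod_l\big((w-a_l)/(3s)\big)$ and $V=Q/\Pi$. Each factor of $\Pi$ has modulus at most $3$ for $|w|\le3s$, at least $2$ for $|w|=12s$, and at least $6$ for $|w|=24s$. Thus
\[
e^{-\nu}3^{-d}\le|V(w_0)|\le|V|_{24s}\le e^\nu6^{-d},
\]
which gives $d\le3\nu$. The function $\nu-\log|V|$ is harmonic and nonnegative on $|w|<6s$, and is at most $6\nu$ at $w_0$. By Harnack's inequality it is at most $54\nu$ on $|w|\le3s$.
\end{proof}

We also need to divide by a polynomial $\Pi$ that has all its zeros in $|w|<12s$ and satisfies $|\Pi|\ge1$ on $|w|=12s$. If $u$ is analytic on $|w|\le12s$, then Hermite's formula gives $u=u_1+\Pi v$, where $u_1$ is a polynomial of degree less than $\deg\Pi$ and
\[
v(w)=\frac1{2\pi i}\int_{|\zeta|=12s}\frac{u(\zeta)\,d\zeta}{\Pi(\zeta)(\zeta-w)}.
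\]
It follows that
\begin{equation}\label{div}
|v|_{3s}\le2|u|_{12s},\qquad |u_1|_{3s}\le(1+2|\Pi|_{3s})|u|_{12s}.
\end{equation}

\subsection{A saddle point estimate}

Let $\eta$ be the value of $Kz^{-W}$ at $w=s$.

\begin{lemma}\label{l:saddle}
Let $W$ be admissible and let $h_j=0$ for $|j|<W$. Then
\begin{equation}\label{eta}
e^{-2\omega}\le\eta\le e^{-\omega},\qquad \eta\le(2T+1)b_W.
\end{equation}
Moreover, for $v$ analytic on $|w|\le3s$ and any integer $D\ge0$,
\begin{equation}\label{saddle}
\big|J_W\big(H(1-w^2/s^2)^Dv\big)\big|\le\|H\|_1\,\eta\,(9D/\omega)^{D/2}\,|v|_{3s},
\end{equation}
with the convention $0^0=1$.
\end{lemma}

\begin{proof}
The function $\Psi=\log(Kz^{-W})$ satisfies
\[
\Psi(0)=0,\qquad \Psi'(w)=\frac{2T(w-s)}{1-w^2}.
\]
Integrating from $0$ to $s$ gives the first part of \eqref{eta}. At $w=s$ we have $z=(T+W)/(T-W)$. Since $b_{j+1}/b_j=(T-j)/(T+j+1)$, the largest term of $K=\sum b_jz^j$ is then the one with $j=W$. This gives the second part.

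Split $H=H_++H_-$ according as $j\ge W$ or $j\le-W$. For $\operatorname{Re}w\ge0$ we have $|H_+|\le\|H_+\|_1|z|^{-W}$. In the integral containing $H_+$, move the contour to the broken line from $-2is$ through $s$ to $2is$. On this line $|w|\le2s$ and $\operatorname{Re}(w-s)^2=-\frac35|w-s|^2$. The formula for $\Psi'$ gives $|\Psi(w)-\Psi(s)-T(w-s)^2|\le T|w-s|^2/10$ there. Hence
\[
|Kz^{-W}|\,|1-w^2/s^2|^D\le\eta\,e^{-T|w-s|^2/2}\,(3|w-s|/s)^D\le\eta\,(9D/\omega)^{D/2}.
\]
The integral of $|dw|/(\pi|1-w^2|)$ over the line is less than $1$. The term $H_-$ is treated by reflecting $w$ to $-w$, and \eqref{saddle} follows.
\end{proof}

\subsection{A peak polynomial}

Next we construct a polynomial that isolates the first node outside the window. It is built from the reproducing kernel of the discrete Laguerre polynomials. Peak polynomials are used for a similar purpose in \cite{BEK}. This lemma concerns only the weights $b_j$, and does not require $W$ to be admissible.

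\begin{lemma}\label{l:peak}
Let $1\le W\le T$, let $r$ be an integer with $1/s\le r\le\omega/66$, and put $\epsilon=r/\omega$. There is a polynomial $P$ of degree less than $3r$ such that $P(W)=1$ and
\begin{align}
|P(j)|\,b_j&\le2e^{-sr}b_W, && j\in\bbZ,\ |j|\ge W,\ j\ne W,\label{peak1}\\
|P(\zeta)|&\le(C/\epsilon)^r, && \zeta\in\mathbb C,\ |\zeta|\le48W.\label{peak2}
\end{align}
\end{lemma}

\begin{proof}
Put $\beta=e^{-s}$ and $\gamma=1-\beta^2\le\min\{1,2s\}$. Define the polynomial
\[
P_0(x)=\frac1{1-\beta^{2r}}\sum_{a=1}^r(-1)^{a-1}\binom ra\gamma^a\binom{x+a-1}{a-1}.
\]
It has degree less than $r$ and generating function
\[
\sum_{x\ge0}P_0(x)t^x=\frac1{1-\beta^{2r}}\left(1-\Big(\frac{\beta^2-t}{1-t}\Big)^r\right).
\]
Thus $P_0(0)=1$. We have $1-\beta^{2r}\ge1/2$, and $|(\beta^2-t)/(1-t)|=\beta$ on $|t|=\beta$. Cauchy's estimate therefore gives
\[
|P_0(x)|\le2e^{s(x-r)},\qquad x=1,2,\ldots.
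\]
For complex $x$, put $Y=2+2s|x|/r$. Then $\gamma^a|\binom{x+a-1}{a-1}|\le(Yr)^{a-1}/(a-1)!\le(eY)^r$. Since $s/r=1/(\epsilon W)$, we obtain
\[
|P_0(x)|\le2(2eY)^r\le(22/\epsilon)^r(1+|x|/W)^r.
\]

Now set
\[
P(\zeta)=P_0(\zeta-W)\Big(\frac{\zeta+W}{2W}\Big)^{2r}.
\]
Then $P(W)=1$ and \eqref{peak2} holds. For integers $x\ge0$ we have $b_{\pm(W+x)}\le e^{-2sx}b_W$, because $(1-s)/(1+s)\le e^{-2s}$. Also $r/W\le s$. So for $j=W+x$ with $x\ge1$,
\[
|P(j)|b_j/b_W\le2e^{s(x-r)}e^{rx/W}e^{-2sx}\le2e^{-sr}.
\]
For $j=-W-x$ with $x\ge0$,
\[
|P(j)|b_j/b_W\le(66/\epsilon)^r\Big(\frac x{2W}\Big)^{2r}e^{-sx}\le(66/\epsilon)^r(\epsilon/e)^{2r}\le e^{-2r}.
\]
Since $s\le1$, this proves \eqref{peak1}.
\end{proof}

\subsection{Main result on extension}

\begin{theorem}[Extension of a recurrence]\label{t:ext}
Let $W$ be admissible and let $Q$ be a $W$-recurrence. Then
\begin{itemize}
\item[(i)] $g$ has a spectral gap at scale $W$;
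\item[(ii)] $h_W=h_{-W}=0$.
\end{itemize}
\end{theorem}

Unlike Lemma \ref{l:base}, part (i) does not require $\omega\le k$. This is what allows the scale to grow.

\begin{proof}
Write $Q=\Pi V$ as in Lemma \ref{l:local}, so that $G\Pi=H/V$ on $|w|\le3s$.

(i) Let $|u|_{12s}=1$, and divide $u=u_1+\Pi v$ as in \eqref{div}. By \eqref{adm}, $\deg u_1<\min\{\omega,k\}$. Applying \eqref{locmom}, and \eqref{saddle} with $D=0$, we get
\[
|J_W(Gu)|\le|J_W(Gu_1)|+|J_W(Hv/V)|\le e^{CL/s}(e^{-3\omega}+\eta)\le e^{-\omega/2}.
\]

(ii) Let $r=\lceil6L/s\rceil$, so that $\epsilon=r/\omega\le7/A$. Take $P$ from Lemma \ref{l:peak}. Since $\|H\|_1\le e^{4L}$, the bound \eqref{peak1} gives
\begin{equation}\label{isolate}
\Big|\sum_jh_jb_jP(j)-h_Wb_W\Big|\le2e^{-2L}b_W<\tfrac12b_W.
\end{equation}
As $h_W$ is an integer, it suffices to show that the sum has modulus at most $b_W/2$.

We first express the sum as a moment. Since $z\,\partial_z=\frac12(1-w^2)\partial_w$, we have
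\[
z\,\partial_z(Kv)=K\,\mathcal Dv,\qquad \mathcal Dv=Twv+\tfrac12(1-w^2)v'.
\]
Hence $\sum_jb_jP(j)z^j=Ku$, where $u=P(\mathcal D)1$ is a polynomial in $w$ of degree less than $3r$. The sum in \eqref{isolate} is therefore $\langle HKu\rangle$. If $\deg v\le3r$, then Bernstein's inequality for a disc gives
\[
|\mathcal Dv|_{12s}\le\Big(12W+\frac r{4s}\Big)|v|_{12s}\le24W|v|_{12s}.
\]
By \eqref{peak2} and Cauchy's estimates for the coefficients of $P$, it follows that $|u|_{12s}\le(C/\epsilon)^r$.

Now divide $Vu$ by $(1-w^2/s^2)^{4r}$, with quotient $v$ and remainder $u_1$. Multiplying by $G\Pi$ gives
\[
Hu=G\,\Pi u_1+H(1-w^2/s^2)^{4r}\,v/V,\qquad |w|\le3s.
\]
Since $L/s\le r$, Lemma \ref{l:local} and \eqref{div} show that $|\Pi u_1|_{3s}$ and $|v/V|_{3s}$ are at most $(C/\epsilon)^r$. Also $\deg(\Pi u_1)\le Cr<\min\{\omega,k\}$. We replace $\langle HKu\rangle$ by $J_W(Hu)$ using \eqref{tail}, and estimate the two resulting terms by \eqref{locmom} and \eqref{saddle}. This gives
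\[
|\langle HKu\rangle|\le(C/\epsilon)^r\big(e^{-3\omega}+\eta\,(36\epsilon)^{2r}\big).
\]
We have $e^{-\omega}=(e^{-1/\epsilon})^r\le\epsilon^{2r}$, so \eqref{eta} gives $e^{-3\omega}\le\eta\,\epsilon^{2r}$. It also gives $\eta\le e^{2L}b_W\le C^rb_W$. Therefore
\[
|\langle HKu\rangle|\le(C\epsilon)^rb_W\le\tfrac12b_W,
\]
and $h_W=0$. The same argument with $P(-\zeta)$ in place of $P(\zeta)$ gives $h_{-W}=0$.
\end{proof}

\section{Proofs of the degree bounds}\label{s:proofs}

Both upper bounds end with the following elementary observation.

\begin{lemma}\label{l:low}
If $f\in\cF(n,m)$ has degree $d\ge1$, then $m\ge(n/(4d))^d$. If, in addition, $Q(E)f=0$ for a nonzero polynomial $Q$ of degree at most $n/12$, then $d\le\log m$.
\end{lemma}

\begin{proof}
Let $t=\lfloor n/d\rfloor\ge n/(2d)$. The constant $\Delta^df$ is a nonzero integer, and $(E^t-1)^df(0)=t^d\Delta^df$. Hence $t^d\le2^dm$, which is the first claim.

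Write $Q(z)=(z-1)^aQ_1(z)$ with $Q_1(1)\ne0$. The operator $Q_1(E)$ preserves degrees, so $\Delta^af=0$. Thus $d<a\le n/12$, and $m\ge3^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $f\in\cF(n,m)$ be nonconstant, with $T$ and $k$ as in \S\ref{s:rec}. It suffices to show that $\deg f\le\log m$ whenever
\[
k\ge C_*T^{1/3}L^{2/3},
\]
where $C_*$ is a sufficiently large constant, chosen after $A$. Since $k\le2T$, this assumption makes $T/L$, $k/L$ and $n$ as large as we wish.

Put $W_0=\lceil(AT^2L)^{1/3}\rceil$ and $W_1=1200W_0$. Then $W_1^2/T\le k$ and $W_1\le T/100$. Every integer in $[W_0,T/100]$ is admissible. By Lemma \ref{l:base}, $g$ has a spectral gap at scale $W_1$.

Suppose that $g$ has a spectral gap at a scale $W\in[W_1,T/200]$, and let $Q$ be given by Theorem \ref{t:rec}. Then $Q$ is a $W_0$-recurrence, and it meets the degree condition for a $W'$-recurrence for every $W'\le2W$. Applying Theorem \ref{t:ext}(ii) successively with $W'=W_0,\ldots,2W-1$ shows that $Q$ is a $2W$-recurrence. By Theorem \ref{t:ext}(i), $g$ has a spectral gap at scale $2W$.

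By induction, $g$ has a spectral gap at some scale in $(T/200,T/100]$. Theorem \ref{t:rec} now gives a nonzero $Q\in\bbZ[z]$ with
\[
N:=\deg Q\le CL,\qquad \|H\|_1\le e^{4L},\qquad h_j=0\quad(|j|\le T/240000).
\]
Put $T'=T-N$. For $|j|\le T'$ we have $h_j=(-1)^j\tilde f(j)$, where
\[
\tilde f(x)=(Q(-E)f)(T+x),\qquad \deg\tilde f\le2T'-(k-2N).
\]

Suppose that one of these $h_j$ is nonzero, and let $W$ be the least value of $|j|$ for which this happens. We apply Lemma \ref{l:peak} with $T'$ in place of $T$, so that $s=W/T'\ge1/240000$, and with $r=\lceil6L/s\rceil\le CL$. Its hypotheses hold because $T/L$ is large. Also $3r\le k-2N$, because $k/L$ is large. So $\tilde f(x)P(\pm x)$ has degree less than $2T'$, and its difference of order $2T'$ vanishes:
\[
\sum_{|j|\le T'}h_j\binom{2T'}{T'+j}P(\pm j)=0.
\]
As in \eqref{isolate}, this forces $|h_{\pm W}|<1/2$, a contradiction.

Thus $\tilde f$ has $2T'+1$ zeros, and vanishes identically. Lemma \ref{l:low} gives $\deg f\le\log m$.
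\end{proof}

\begin{proof}[Proof of Corollary \ref{c:inter}]
If $\log m=o(n)$, then $\Gamma(n,m)=o(n)$ by Theorem \ref{t:main}. This gives one direction of (a), and the other is shown in \S\ref{s:ex}.

For (b), it remains to consider degrees $1\le d\le\log m\le c\log n$. Lemma \ref{l:low} gives $d\le c\log n/\log(n/(4d))=c+o(1)$. As $d$ is an integer, $d\le c$ for large $n$. Finally, a polynomial of degree one in $\cF(n,m)$ has a nonzero integer slope, which is impossible if $m<n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:fourier}]
We may assume that $n\ge3$. Write $F(x)=\phi(|x|)$, where $|x|=\sum_ix_i$, and put $k=\Gamma(n-1,2)+1$. Suppose that $\widehat F(S)=0$ for $1\le|S|\le k$. Then the function $F(x,1)-F(x,0)$ on $\{0,1\}^{n-1}$ has no Fourier coefficients of order less than $k$.

Multiplication by $(-1)^{|x|}$ replaces each set $S$ by its complement. The product is symmetric, so it equals $f(|x|)$ for a polynomial $f$ with
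\[
\deg f\le n-1-k,\qquad f(j)=(-1)^j(\phi(j+1)-\phi(j)).
\]
Since $f+1\in\cF(n-1,2)$, the definition of $k$ forces $f$ to be constant. Then $\phi$ is constant or alternating, contrary to assumption. Theorem \ref{t:main} bounds $k$.
\end{proof}

For Theorem \ref{t:large} we use the estimate
\[
\pi(x+x^{0.525})-\pi(x)\ge0.09\,x^{0.525}/\log x,
\]
valid for all large $x$ \cite[p.\ 562]{BHP}. Summing it over consecutive intervals gives the following. For large $n$ and $R\ge2n^{0.525}$, the primes in any interval $(a,a+R]\subset[n/4,n]$ have product at least $e^{R/25}$. The passage from recurrences modulo many primes to an exact recurrence is in the spirit of Perelli \& Zannier \cite{PZ}.

\begin{proof}[Proof of the upper bound in Theorem \ref{t:large}]
Let $R=\lceil400L+2n^{0.525}\rceil$. We may assume that $n$ is large and $R\le n/80$, since otherwise the bound is trivial. Then each interval of length $R$ used below contains primes with product at least $e^{16L}$. Let $f\in\cF(n,m)$ have degree less than $B:=n-20R$. We show that $\deg f\le\log m$.

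We use the following fact twice.
\begin{quote}
$(*)$ Let an integer matrix have $5R$ columns and entries of modulus at most $m$. Suppose that its rank is at most $3R$ modulo each prime in a set whose product exceeds $e^{4L}$. Then it has a nonzero integer null vector with entries of modulus at most $e^{4L}$.
\end{quote}
Indeed, each minor of order $4R$ is divisible by $p^R$ for all these primes, and has modulus at most $(4Rm)^{4R}\le e^{4RL}$. So it vanishes, and Siegel's lemma applies.

Let $p=B+t$ be prime, with $1\le t\le R$. An integer-valued polynomial of degree less than $p$ is $p$-periodic modulo $p$. Form the matrix whose row $j$, for $0\le j\le17R$, consists of
\[
f(j+l)\quad(0\le l<2R),\qquad f(B+j+l)\quad(0\le l<3R).
\]
Modulo $p$, each of the first $2R$ columns equals one of the last $3R$. By $(*)$, there are integer polynomials $Q_1,Q_2$, not both zero, of degrees less than $2R$ and $3R$, with
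\[
(Q_1(E)f)(j)+(Q_2(E)f)(B+j)=0,\qquad 0\le j\le17R.
\]
Their coefficients have modulus at most $e^{4L}$. For the same $j$, the polynomial $U_p=z^tQ_1+Q_2$ satisfies $(U_p(E)f)(B+j)\equiv0\pmod p$.

Discard the primes that divide the lowest nonzero coefficient of $Q_1$ or of $Q_2$. If both polynomials are nonzero, discard also the prime, if any, for which $z^tQ_1$ and $Q_2$ vanish at $0$ to the same order. The remaining primes have product at least $e^{16L-9L}$. For each of them, $U_p$ is nonzero modulo $p$ and has degree less than $3R$.

Now consider the matrix $(f(B+j+l))$ with $0\le j\le15R$ and $0\le l<5R$. Modulo each remaining prime, its kernel contains $z^aU_p$ for $0\le a<2R$. By $(*)$, there is a nonzero integer polynomial $Q$ of degree less than $5R$ such that $\tilde f=Q(E)f$ vanishes at $B,\ldots,n'$, where $n'=n-5R$. Moreover $|\tilde f|\le e^{5L}$ at $0,\ldots,n'$. For $0\le j\le14R$ we have $\tilde f(j)\equiv\tilde f(j+p)=0$ modulo every prime $p\in(B,B+R]$. So $\tilde f$ vanishes at these nodes too.

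Suppose that $\tilde f$ does not vanish at all of $0,\ldots,n'$. After reflecting if necessary, there is an integer $x\in[2R,n'/2]$ such that $\tilde f(x)\ne0$, while $\tilde f$ vanishes at those of these nodes that lie outside $[x,n'-x]$. Put $b=x-2R$, and let $p\in(n'-x-R,n'-x]$ be prime. Then $p+b>B$, so $\Delta^{p+b}\tilde f=0$. Since $\Delta^p\equiv E^p-1\pmod p$,
\[
\tilde f(x)=\Delta^b\tilde f(2R)\equiv\Delta^b\tilde f(2R+p)=0\pmod p.
\]
The last difference vanishes because its nodes lie in $(n'-x,n']$. These primes have product greater than $|\tilde f(x)|$, a contradiction.

Thus $\tilde f$ vanishes identically, and Lemma \ref{l:low} gives $\deg f\le\log m$. Hence $\Gamma(n,m)\le20R$.
\end{proof}

\section{Examples}\label{s:ex}

We finish the proofs with two families of examples.

First, suppose that $\log m\ge cn$ for some $c>0$ and infinitely many $n$. Choose $\delta\in(0,1/2)$ with $\delta\log(e/\delta)<c$, and put $d=\lceil\delta n\rceil$. The polynomial $\binom xd$ has integer values between $0$ and $(en/d)^d$ at the nodes. It therefore belongs to $\cF(n,m)$ for infinitely many $n$. This completes the proof of Corollary \ref{c:inter}(a).

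Second, let $\log m\le n/2$ and $k=\lfloor\frac14\log(m/2)\rfloor$. We may assume that $k\ge1$. Put $M=\lfloor m/2\rfloor$. There are $(M+1)^{\lceil n/2\rceil}$ polynomials in $\cF(n,M)$ that vanish at $0,\ldots,\lfloor n/2\rfloor$. For these, the vector
\[
\big(\Delta^{n-k+1}f(j)\big)_{0\le j<k}
\]
takes at most $(2^n(M+1))^k$ values. Since $k\le n/8$ and $\log(M+1)\ge4k$, two of the polynomials give the same vector. Their difference has degree at most $n-k$. It is nonzero and has more than $n/2$ zeros, so its degree exceeds $\log m$. Adding $M$ places it in $\cF(n,m)$. Thus $\Gamma(n,m)\ge k$, which completes the proof of Theorem \ref{t:large}.

\section{Conclusions and outlook}\label{s:concl}

We have shown that polynomials with subexponentially bounded integer values at equispaced nodes have no intermediate degrees, and we have found the exact order of the drop in degree for large ranges. For Boolean values, the exponent in the bound of von zur Gathen \& Roche falls from $0.525$ to $1/3$. Three questions remain.

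First, the conjecture $\Gamma(n,1)=O(1)$ is not resolved here. Our argument needs a recurrence of order $L/s^2$ to fit inside a window of length $sn$, and this fails once $k$ is smaller than $n^{1/3}L^{2/3}$. Going further seems to require arithmetic information that we have not used.

Second, Theorem \ref{t:large} suggests that $\Gamma(n,m)=O(\log(2m))$ for all $m$. This would contain the original conjecture, and by \S\ref{s:ex} it would be sharp.

Third, the vanishing moments could be taken with respect to a biased binomial weight or a multinomial weight. These correspond to symmetric functions on biased cubes and on larger alphabets. The multinomial case would need a substitute for Lemma \ref{l:local}, which factors a polynomial in one variable.

\end{document}
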